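# The sharp integrability threshold for the Harnack inequality in nondivergence form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $a(x):D^2u=0$ in dimension $d$, where $\lambda(x)I\le a(x)\le I$ and $1/\lambda\in L^p$. Bowman conjectured that the Harnack inequality holds for $p>d-1$. We show that for $d\ge3$ it holds if and only if $p>d(d-1)$, and we find the order of the logarithm of the best constant. For $d=2$ it holds if and only if $p\ge1$. The construction also proves Mooney's conjecture that the optimal $W^{2,\varepsilon}$ exponent for supersolutions with ellipticity ratio $\Lambda$ has order $\Lambda^{1-d}$.

## 1. Introduction

Throughout, $n=d-1$ and $q=p/n$. Let $\lambda:B_5\to(0,1]$ be continuous, and let $\mathcal P^-_\lambda(X)$ and $\mathcal P^+_\lambda(X)$ be the minimum and maximum of $a:X$ over $\lambda I\le a\le I$. A continuous $u$ is a *supersolution* if $\mathcal P^-_\lambda(D^2u)\le0$ in the viscosity sense. It is a *solution* if also $\mathcal P^+_\lambda(D^2u)\ge0$. Define
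$$H(p,\Gamma)=\sup\Big\{\frac{\sup_{B_1}u}{\inf_{B_1}u}:\ u>0\text{ is a solution in }B_5\text{ for some }\lambda\text{ with }\int_{B_5}\lambda^{-p}\le\Gamma\Big\}.$$
The Harnack inequality *holds for $p$* if $H(p,\Gamma)<\infty$ for all $\Gamma$.

### Previous results

In divergence form the corresponding threshold is $(d-1)/2$, by Bella and Schäffner [BS], who improved on Trudinger [T]. In nondivergence form, Armstrong and Smart [AS] proved oscillation decay for $p\ge d$. The best results on the Harnack inequality are due to Bowman [B]:

* It holds for $p>\frac{d-1}{2}\big(d+2+\sqrt{d(d+4)}\big)$.
* It fails for $p<d-1$ when $d\ge3$.
* Positive supersolutions satisfy an $L^\tau$ bound on $\log(u/\inf u)$ for $\tau<(p-d+1)/d$.

Bowman conjectured that the Harnack inequality holds for every $p>d-1$.

Two related questions concern $\underline\Theta_u(x)$, the least opening of a concave paraboloid touching a bounded supersolution $u$ from below at $x$.

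* For $\lambda\equiv1/\Lambda$, Mooney [M] proved $L^\varepsilon$ bounds for $\underline\Theta_u$, and for positive supersolutions, with $\varepsilon=c(d)\Lambda^{1-d}$. He conjectured that this order is optimal for $\underline\Theta_u$ [M, Remark 2.2]. The examples of Armstrong, Silvestre and Smart [ASS] give only $\varepsilon\le C/\Lambda$.
* For $1/\lambda\in L^p$ with $p>n$, Kim and Lee [KL] bounded $\log(1+\underline\Theta_u)$ in $L^q$. For $d\ge3$ they left the exponents in $(q,p]$ open.

### New results

**Theorem 1.** Let $d\ge3$.

(a) If $p\le d(d-1)$, then $H(p,\Gamma)=\infty$ for all $\Gamma\ge\Gamma_0(d)$.

(b) If $p>d(d-1)$, there are $c,C,\Gamma_0>0$, depending on $d$ and $p$, such that
$$c\,\Gamma^{1/(q-d)}\le\log H(p,\Gamma)\le C\,\Gamma^{1/(q-d)}\qquad(\Gamma\ge\Gamma_0).$$

The examples are smooth solutions of linear equations with smooth diagonal coefficients. For $d=2$, the Harnack inequality holds if and only if $p\ge1$.

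Thus Bowman's conjecture is true in the plane and false in every higher dimension. For $d=3$ the open range was $2\le p\le5+\sqrt{21}$, and the answer is $p>6$.

**Theorem 2.** Let $d\ge2$ and $p\ge d-1$. Every positive supersolution in $B_5$ satisfies
$$\int_{B_3}\log_+^q\frac{u}{\inf_{B_1}u}\le C(d,p)\int_{B_5}\lambda^{-p}.$$
For an exponent larger than $q$, the left side admits no bound in terms of $\int\lambda^{-p}$.

**Theorem 3.** Let $d\ge2$.

(a) Let $\lambda\equiv1/\Lambda$ with $\Lambda\ge C(d)$, and let $\varepsilon\ge C(d)\Lambda^{1-d}$. There are uniformly bounded smooth supersolutions $u_k$ with $\int_{B_{1/2}}\underline\Theta_{u_k}^{\varepsilon}\to\infty$. There are positive smooth supersolutions $v_k$ with $v_k(0)=1$ and $\int_{B_{1/2}}v_k^\varepsilon\to\infty$.

(b) If $\tau>q$, there are uniformly bounded smooth supersolutions, with $\int\lambda^{-p}$ bounded, for which $\int_{B_{1/2}}\log^\tau(1+\underline\Theta_u)$ is unbounded.

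Part (a) proves Mooney's conjecture, and part (b) answers the question of Kim and Lee.

### Method and credit

We start from an idea of Huang and Ma [HM] in stochastic homogenization. They divide out the clock $\operatorname{tr}a$ and measure degeneracy by the weight
$$\mathcal D=(\det\hat a)^{-1},\qquad\hat a=a/\operatorname{tr}a.$$
If $\mu\le1$ is the largest eigenvalue of $a$, then $\operatorname{tr}a\le d\mu$ and $\det a\ge\mu\lambda^n$. Hence
$$\mathcal D\le d^d\lambda^{-n}.\tag{1}$$
Huang and Ma use moments of this weight in their convex-envelope contraction. We show that the same weight decides the deterministic Harnack problem: for $d\ge3$ the exact condition is $\mathcal D\in L^q$ with $q>d$.

The positive results combine this weight with Mooney's sliding argument [M], also used in [KL], and a stopping-time argument of Fefferman–Stein type. Proposition 2.4 is a variant of Bowman's logarithmic maximum principle. The planar argument is in the spirit of Serrin [Se].

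The counterexample starts with a large subsolution that is positive only in a thin tube, and a tiny positive supersolution. We lower the first and raise the second until they are ordered, and then find a solution between them. Each step gains a constant factor on average, has ellipticity ratio of order $K$, and is blocked only on a volume fraction of order $K^{-n}$. This fraction is the reciprocal of the weight (1), which is why the two bounds match. The laminations are inspired by Faraco's staircase laminates [F].

## 2. The positive results

Call a locally semiconcave $u$ a *supersolution with weight $\mathcal D$* if for almost every $x$ there is a positive definite $\hat a$ with
$$\operatorname{tr}\hat a=1,\qquad(\det\hat a)^{-1}\le\mathcal D(x),\qquad\hat a:D^2u(x)\le0.$$
Call $u$ a *subsolution with weight $\mathcal D$* if $-u$ is a supersolution with that weight. Necessarily $\mathcal D\ge1$.

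These classes contain the $C^2$ solutions of linear equations with measurable coefficients. The inf-convolutions of a viscosity supersolution are semiconcave supersolutions for ellipticity functions converging locally uniformly to $\lambda$; see [KL, Section 2]. The same holds for sup-convolutions of subsolutions. Therefore Propositions 2.2–2.4 pass to viscosity super- and subsolutions, with $\mathcal D=d^d\lambda^{-n}$.

**Lemma 2.1.** Let $u$ be a supersolution with weight $\mathcal D$ near a closed ball $\bar B$, and let $\sigma>0$. Let $E\Subset B$ be a Borel set of points, each of which minimizes $u+\frac\sigma2|\cdot-y|^2$ over $\bar B$ for some vertex $y$. Then $u$ is differentiable on $E$, the vertex is $y(x)=x+Du(x)/\sigma$, and $|y(E)|\le\int_E\mathcal D$.

*Proof.* On $E$ the function $u$ is touched from both sides by paraboloids of fixed opening. So $y$ is Lipschitz on $E$, with derivative $I+D^2u/\sigma\ge0$ almost everywhere; see [M, Lemma 3.3]. The arithmetic–geometric mean inequality gives
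$$\det\hat a\,\det(I+D^2u/\sigma)\le\big(\hat a:(I+D^2u/\sigma)/d\big)^d\le1.$$
Apply the area formula. ∎

**Proposition 2.2.** If $u>0$ is a supersolution with weight $\mathcal D$ near $\bar B_{4r}$, then
$$\int_{B_r}\log\frac u{\inf_{B_r}u}\le C(d)\int_{B_{4r}}\mathcal D.$$

*Proof.* Normalize so that $r=1$ and $\inf_{B_1}u=1$. For $\sigma\ge1$ and $y\in\bar B_1$, put
$$m_\sigma(y)=\min_{\bar B_4}\big(u+\tfrac\sigma2|\cdot-y|^2\big)\le3\sigma.$$
Let $A_\sigma$ be the compact set of all minimizers as $y$ ranges over $\bar B_1$. A minimizer satisfies $|x-y|^2\le6$, so $A_\sigma\subset B_4$. Also $u\le3\sigma$ on $A_\sigma$.

A point $x$ lies in $A_\sigma$ exactly when $u$ is differentiable at $x$, the point $x+Du(x)/\sigma$ lies in $\bar B_1$, and
$$u(\xi)\ge u(x)+Du(x)\cdot(\xi-x)-\tfrac\sigma2|\xi-x|^2\qquad(\xi\in\bar B_4).$$
For fixed $x$ these conditions define an interval of values of $\sigma$. Hence the sets $A_{2^{k+1}}\setminus A_{2^k}$, $k\ge0$, are disjoint.

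Fix $\sigma$ and set
$$G(x)=\sigma|x|^2+\max_{y\in\bar B_1}\big(m_\sigma(y)-\tfrac\sigma2|x-y|^2\big).$$
Then $G\le u+\sigma|\cdot|^2$ on $\bar B_4$, with equality on $A_\sigma$. Since $G-\frac\sigma2|\cdot|^2$ is convex, $(\partial G)^{-1}$ is single-valued and $1/\sigma$-Lipschitz.

Take $x\in B_1\setminus A_\sigma$, let $y$ attain the maximum defining $G(x)$, and put $y'=(x+y)/2\in\bar B_1$. Then $2\sigma y'\in\partial G(x)$. Let $x'\in A_{2\sigma}$ be a minimizer with vertex $y'$, so that $Du(x')+2\sigma x'=2\sigma y'$. If $x'\in A_\sigma$, then $2\sigma y'\in\partial G(x')$. This forces $x'=x$, a contradiction.

So $y'$ is the vertex of a point of $A_{2\sigma}\setminus A_\sigma$, and $x=(\partial G)^{-1}(2\sigma y')$ is a 2-Lipschitz function of $y'$. By Lemma 2.1,
$$|B_1\cap\{u>3\sigma\}|\le|B_1\setminus A_\sigma|\le2^d\int_{A_{2\sigma}\setminus A_\sigma}\mathcal D.$$
Sum over $\sigma=2^k$ and use $\mathcal D\ge1$. ∎

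**Proposition 2.3.** If $u>0$ is a supersolution with weight $\mathcal D$ in $B_4$ and $q\ge1$, then
$$\int_{B_3}\log_+^q\frac u{\inf_{B_1}u}\le C(d,q)\int_{B_4}\mathcal D^q.$$

*Proof.* Let $Q$ be an open cube of diameter $1/10$ meeting $B_3$, and put $v=\log(u/\inf_Qu)$. We claim that $\|v\|_{L^q(Q)}\le C\|\mathcal D\|_{L^q(B_4)}$. For $q=1$ this follows from Proposition 2.2.

Let $q>1$, and let $f$ be the Hardy–Littlewood maximal function of $\mathcal D1_{B_4}$. For $t>0$, the maximal dyadic subcubes $Q'$ with $\inf_{Q'}v>t$ partition $\{v>t\}$ up to a null set. The parent $\hat Q$ of $Q'$ has $\inf_{\hat Q}v\le t$. Proposition 2.2 on the ball circumscribed about $\hat Q$ gives
$$\int_{Q'}(v-t)\le\int_{\hat Q}\big(v-\inf_{\hat Q}v\big)\le C\int_{Q'}f.$$
Thus $\int_Q(v-t)_+\le C\int_{Q\cap\{v>t\}}f$. Multiplying by $t^{q-2}$ and integrating gives $\int_Qv^q\le C\int_Qv^{q-1}f$. Hölder's inequality and the maximal theorem prove the claim.

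Cover $\bar B_3$ by a fixed finite family of such cubes. By the claim, $\log\inf_Qu$ changes by at most $C\|\mathcal D\|_{L^q}$ between overlapping cubes. One of the cubes has $\inf_Qu\le\inf_{B_1}u$. The result follows. ∎

With (1), this proves the estimate in Theorem 2.

**Proposition 2.4.** Let $u$ be a subsolution with weight $\mathcal D$ in $B_3$, let $q>d$, and suppose that $L=\log_2\sup_{B_1}u\ge2$. Then
$$L^{q-d}\le C(d,q)\int_{B_2}(\log_+u)^{q-1}\mathcal D.$$

*Proof.* Put $t_k=2^{L+k}$ and $\rho_0=1$. For $k\ge1$, let $\rho_k$ be the largest $\rho\le2$ with $\max_{\bar B_\rho}u\le t_k$. The numbers $r_k=\rho_{k+1}-\rho_k$ sum to 1.

If $r_k>0$, choose $x_k\in\bar B_{\rho_k}$ with $u(x_k)=t_k$. On $\bar B_{r_k}(x_k)$ we have $u\le2t_k$. For $|y-x_k|\le r_k/4$, the function $u-8t_kr_k^{-2}|\cdot-y|^2$ is at least $t_k/2$ at $x_k$ and negative on the boundary of this ball. Lemma 2.1 applied to $-u$ gives
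$$r_k^d\le C\int_{B_2\cap\{t_k/2\le u\le2t_k\}}\mathcal D.$$
These sets have bounded overlap. By Hölder's inequality,
$$1\le\Big(\sum_k(L+k)^{-\frac{q-1}{d-1}}\Big)^{d-1}\sum_k(L+k)^{q-1}r_k^d\le CL^{d-q}\int_{B_2}(\log_+u)^{q-1}\mathcal D.\qquad∎$$

Apply Proposition 2.4 to $u/\inf_{B_1}u$, and then use Hölder's inequality and Proposition 2.3. For positive solutions and $q>d$ we obtain
$$\log\frac{\sup_{B_1}u}{\inf_{B_1}u}\le C\Big(\int_{B_4}\mathcal D^q\Big)^{1/(q-d)}.$$
By (1), this is the upper bound in Theorem 1(b).

**Proof of Theorem 1 for $d=2$.** Let $u>0$ be a solution, let $\Gamma=\int_{B_5}\lambda^{-1}$, and let $0<t<\sup_{B_1}u$. By the maximum principle, $\{u>t\}$ contains a simple polygonal arc crossing the annulus $\{1<|x|<3\}$. A lift of this arc divides the universal cover of the annulus into two open sets $U_\pm$.

Move a disc of radius $1/5$ along the lift of the circle $|x|=2$. By continuity, in some position $\Delta$ each of $U_\pm$ occupies half of its area. Identify the concentric open disc of radius 1 with its projection. On it, define $u_\pm=\min(u,t)$ in $U_\pm$ and $u_\pm=t$ elsewhere. These functions are constant near the arc, so they are supersolutions.

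Each of $u_\pm$ equals $t$ on half of $\Delta$, so Proposition 2.2 gives $u_\pm\ge te^{-C\Gamma}$ on $\Delta$. Hence $u\ge te^{-C\Gamma}$ on $\Delta$. Proposition 2.3 with $q=1$ now gives $t\le e^{C\Gamma}\inf_{B_1}u$. This proves the Harnack inequality for $p\ge1$.

For $p<1$, take
$$u=\sqrt{x_2^2+\epsilon^2}+\eta(30+x_2^2-x_1^2),\qquad\frac1\lambda=1+\frac{\epsilon^2}{2\eta(x_2^2+\epsilon^2)^{3/2}}.$$
Then $u>0$ in $B_5$ and $u_{11}+\lambda u_{22}=0$. For fixed $\eta$, $\int_{B_5}\lambda^{-p}\to|B_5|$ as $\epsilon\to0$. But $u(0)=\epsilon+30\eta$ and $\sup_{B_1}u\ge1$. ∎

## 3. The basic construction

Write $\mathbf dw=(w_{11},\dots,w_{dd})$, and compare vectors componentwise. The *size* of $h\in\mathbb R^d$ is $\max_jh_j$. Call $h$ *$\Lambda$-admissible* if its size $\kappa$ is positive and $\min_jh_j\ge-\Lambda\kappa$. Any larger vector is then also $\Lambda$-admissible.

If $\mathbf dw(x)$ is $\Lambda$-admissible, let $a$ be diagonal, with 1 in the position of a largest entry and $1/(d\Lambda)$ elsewhere. Then
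$$a:D^2w(x)>0.\tag{2}$$

A *label* for $w$ on a closed cube $Q$ is a constant vector $h$ with $\mathbf dw\ge h$ on $Q$. We repeatedly subtract from $w$ a function $0\le P\in C_c^\infty(\operatorname{int}Q)$, partition $Q$ into finitely many cubes, and give these new labels. Some cubes are declared *waste* and are never modified again. A construction on the unit cube is transferred to $x_Q+[0,\ell]^d$ by $P\mapsto\ell^2P((\cdot-x_Q)/\ell)$.

Probabilities and expectations refer to a uniformly chosen point of the initial cube, so they are volume fractions and averages.

Fix $\nu\ge2d+6$. Let $K$ be a large integer, and let $\delta$ be the power of 2 in $(K^{-\nu}/2,K^{-\nu}]$. Constants may depend on $d$ and $\nu$, but never on $K$.

### 3.1 Walls

Let $\|s\|=\operatorname{dist}(s,\mathbb Z)$. Fix a smooth, even, 1-periodic function $g$, increasing on $[0,\frac12]$, with $g(0)=0$ and $g''=-1$ on $[\frac18,\frac78]$. On that interval $|g'|\le3/8$. Put $g_0=g(3/16)$. For $2\le k\le d$ and $M\ge1$, define
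$$\Psi_{k,M}(y)=e^{\sum_jg(y_j)}\sum_{I\subset\{1,\dots,d\},\ |I|=k}\Big(\sum_{i\in I}e^{-2M(g(y_i)-g_0)}\Big)^{-1/2}.$$

**Lemma 3.1.** The function $\Psi=\Psi_{k,M}$ has the following properties, with constants independent of $M$.

(a) $\Psi\le Ce^{CM}$, and $|D^r\Psi|\le CM^r\Psi$ for $r\le3$.

(b) If at least $k$ coordinates have $\|y_j\|\ge\frac14$, then $\Psi\ge ce^{cM}$. If fewer than $k$ have $\|y_j\|>\frac18$, then $\Psi\le Ce^{-cM}$.

(c) If $\|y_j\|=\max_i\|y_i\|\ge\frac18$, then $\Psi_{jj}\le-\Psi/2$.

*Proof.* Write each summand, including the prefactor, as $e^f$. Then $|D^rf|\le CM^r$ for $1\le r\le3$. Also $\Psi$ is comparable to $e^{M(g(s)-g_0)}$, where $s$ is the $k$-th largest of the $\|y_j\|$. This gives (a) and (b).

For (c), let $\omega=e^{-2Mg(y_j)}/\sum_{i\in I}e^{-2Mg(y_i)}$ if $j\in I$, and $\omega=0$ otherwise. Then $\omega\le\frac12$, and
$$f_{jj}+f_j^2=-(1+M\omega)+g'(y_j)^2\big[(1+M\omega)^2-2M^2\omega(1-\omega)\big].$$
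The bracket is at most 2, because $(1+M\omega)^2\le2+2M^2\omega^2$. So $f_{jj}+f_j^2\le-1+\frac9{32}\le-\frac12$. ∎

### 3.2 Lamination

The next lemma raises one entry of a label on most of a cube. When $t$ is small, a typical point stays in a subcube whose side does not depend on $K$. This is what allows us to reach the endpoint exponent.

**Lemma 3.2.** Fix a direction $j$ and $t,\theta\in[K^{-3},\frac12]$. There are $0\le P\in C_c^\infty((0,1)^d)$ and a partition of $[0,1]^d$ into *up*, *down* and *waste* cubes such that:

(a) $|P_{ii}|\le\theta$ for $i\ne j$ and $-P_{jj}\ge-3/t$ everywhere. On up cubes, $-P_{jj}\ge1-\theta$.

(b) $\mathbb P(\text{down})\le Ct$ and $\mathbb P(\text{waste})\le C\delta$.

(c) $\|P\|_{C^3}\le K^C$. The sides $\ell'$ of the cubes lie in $[K^{-C},\theta]$, and
$$\mathbb E\log(1/\ell')\le C\log(1/\theta)+Ct\log K.$$

*Proof.* Choose a smooth 1-periodic $\beta$ of mean 1, supported in $(0,t)+\mathbb Z$, with $0\le\beta\le2/t$ and $|\beta'|\le C/t^2$. Let $\gamma$ be periodic with $\gamma''=\beta-1$ and $\min\gamma=0$. Then $|\gamma|,|\gamma'|\le1$.

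Let $\varrho$ be the distance to the boundary of the cube. Take a smooth partition of unity $(\chi_k)_{k\ge1}$ of the open cube, with $\chi_k\ge0$ supported in
$$\Omega_k=\{2^{-k-1}\le\varrho\le2^{-k+1}\}$$
and $|D^r\chi_k|\le C2^{kr}$. Put $\pi_k=c\theta2^{-k}$ and
$$P=\sum_{2^{-k}\ge\delta}\chi_k\,\pi_k^2\,\gamma(x_j/\pi_k).$$
Then $\|P\|_{C^3}\le K^C$. For small $c$, the vector $-\mathbf dP$ differs from
$$e_j\sum_{2^{-k}\ge\delta}\chi_k\big(1-\beta(x_j/\pi_k)\big)$$
by at most $\theta$ in each entry. This gives the global bounds in (a). It also gives $-P_{jj}\ge1-\theta$ outside $\{\varrho<\delta\}\cup Z$, where
$$Z=\bigcup_{2^{-k}\ge\delta}\Omega_k\cap\{x_j/\pi_k\in[0,t]+\mathbb Z\}.$$
For $s\le2^{-k}$, the $Cs$-neighbourhood of the $k$-th piece of $Z$ has volume at most
$$C2^{-k}(t+s/\pi_k).\tag{3}$$

Divide the unit cube into cubes of side $\delta^3$. Those in $\{\varrho\le\delta\}$ are waste. The others that meet $Z$ are down. Merge the remaining ones into maximal dyadic cubes, and call these up. Summing (3) with $s=\delta^3$ proves (b).

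Let $s\ge\delta^3$ be dyadic. Every cube of side less than $s$ lies in the $Cs$-neighbourhood of $Z\cup\{\varrho\le\delta\}$. The boundary layer and the pieces with $2^{-k}\le\sqrt s$ contribute volume at most $C(\sqrt s+\delta)$. Applying (3) to the other pieces gives
$$\mathbb P(\ell'<s)\le C(\sqrt s/\theta+t).$$
Sum the minimum of this bound and 1 over the $O(\log K)$ values of $s$. This gives the expectation in (c). Finally, divide every cube of side greater than $\theta$ into cubes with side in $(\theta/2,\theta]$. ∎

### 3.3 The cycle

**Lemma 3.3.** For every sufficiently large constant $\Lambda_0$, the following holds for large $K$, with constants that may depend on $\Lambda_0$.

Let $h$ be a $\Lambda_0$-admissible label of size $\kappa$ on a cube $Q$ of side $\ell$. There are $0\le P\in C_c^\infty(\operatorname{int}Q)$ and a partition of $Q$ into *active*, *frozen* and *waste* cubes $Q'$, each with a side $\ell'$ and a real *score* $X$, such that:

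(i) Everywhere on $Q$, the vector $h-\mathbf dP$ is $2K$-admissible and has size at least $\kappa/8$. Active and frozen cubes carry labels $h'\le h-\mathbf dP$ of size $\kappa'\ge\kappa/8$. These labels are $\Lambda_0$-admissible and $2K$-admissible, respectively.

(ii) $\mathbb P(\text{frozen})\le CK^{-n}$ and $\mathbb P(\text{waste})\le C\delta\log K$.

(iii) $-\log^3K\le X\le C$ and $\mathbb EX\ge2$. On labelled cubes, $\kappa'\ell'^4\ge e^X\kappa\ell^4$.

(iv) On labelled cubes, $\kappa'\ell'^2\le\max\{\kappa\ell^2,\min_{Q'}P\}$.

(v) If $\kappa=\ell=1$, then $\|P\|_{C^3}$, $\kappa'$ and $1/\ell'$ are at most $\exp(\log^3K)$.

We call this operation a *cycle*. By (iii), it multiplies each of $\kappa$ and $\kappa\ell^2$ by at least $e^X$.

*Proof.* By scaling, assume $\kappa=\ell=1$. Write $\Lambda_0=M^3$. Within this proof, $C$ and $c$ are independent of $M$.

**Step 1: making all entries positive.** Let $R\ge14$ be a large constant. We work in rounds $r=0,1,\dots$, and put $\kappa_r=R^r$. At the start of round $r$ the label has size $\kappa_r$. Each entry is either *fresh*, meaning at least $-\Lambda_0\kappa_r$, or equal to $-K\kappa_r/R$. In round 0 all entries are fresh.

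To *treat* direction $j$, put $b=\Lambda_0$ if it was fresh at the start of the round, and $b=K/R$ otherwise. Put $\alpha=b+R+1$. On each current cube subtract $\alpha\kappa_r$ times the rescaled function of Lemma 3.2, with
$$t=6\alpha/K,\qquad\theta=1/(2d\alpha).$$
Each direction is treated at most once per round. So the $\theta$-errors lower any entry by at most $\kappa_r/2$ during the round.

It follows from Lemma 3.2(a) that all entries stay above $-K\kappa_r$, at every point. An entry that goes up stays at least $R\kappa_r$ for the rest of the round. A fresh entry goes down with conditional probability at most $C\Lambda_0/K$. Any other entry goes down with conditional probability at most $C/R$. Fix $R$ so that $C/R\le\frac12$.

A round runs as follows. Choose $i$ with entry $\kappa_r$, and treat the $n$ other directions one after another.

* If all of them go down, stop and call the cube frozen. Its label is $\kappa_r/2$ in position $i$ and $-K\kappa_r$ elsewhere.
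* Otherwise treat $i$ too. Label the up directions by $R\kappa_r$ and the down directions by $-K\kappa_r$. If all directions are up, stop and call the cube *convex*. If not, start the next round.

At every moment some entry is at least $\kappa_r/2$, including on waste cubes. So $2K$-admissibility is preserved.

Each round ends the procedure with conditional probability at least $2^{-d}$. After $C\log K$ rounds the cubes still running have volume at most $\delta$, and we declare them waste. The total waste is at most $C\delta\log K$.

Call it an *accident* when a fresh entry goes down. Given any history, the expected number of further treatments is at most $C$. So the conditional probability of a further accident is at most $C\Lambda_0/K$. Freezing requires an accident in each of $n$ different directions. Therefore
$$\mathbb P(\text{frozen})\le(C\Lambda_0/K)^n.$$

At most $d$ treatments begin before an accident has occurred. By Lemma 3.2(c), each decreases the logarithm of the side by at most $C\log M$ in expectation. All later treatments together decrease it by at most $C\log^2K$, and they occur with probability at most $C\Lambda_0/K$. So the total expected decrease is at most $C\log M$ for large $K$.

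Finally, each round multiplies the size by at most $R$ and the side by at most $1/R$. So the product of the size and the squared side does not increase in this step.

**Step 2: digging a well.** On a convex cube the label is a multiple, at least 1, of $\mathbf 1=(1,\dots,1)$. Rescale so that the cube is $[0,1]^d$ and the label is $\mathbf 1$. Subtract $P_0=\chi\Psi_{d,M}$, where $\chi\in C_c^\infty((0,1)^d)$ is a fixed cutoff equal to 1 on $[\frac18,\frac78]^d$.

Outside $[\frac18,\frac78]^d$, the function $P_0$ and its first three derivatives are $O(M^3e^{-cM})$. Inside, Lemma 3.1(c) applies. So for large $M$ the vector $H_0=\mathbf 1-\mathbf dP_0$ satisfies
$$\max H_0\ge\tfrac14(1+P_0),\qquad|H_0|\le CM^2(1+P_0),\qquad|DH_0|+|DP_0|\le CM^3(1+P_0).$$

Divide the cube into equal dyadic cubes of side comparable to $M^{-4}$. Call them active, and label each by the componentwise minimum of $H_0$. At any point of such a cube, the label has size at least $(1+P_0)/8$ and entries bounded by $CM^2(1+P_0)$. So it is $M^3$-admissible. Its size times the squared side is at most $\max\{1,\min P_0\}$. This proves (i) and (iv).

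Call the cubes in $[\frac14,\frac34]^d$ *central*. By Lemma 3.1(b), their labels have size at least $e^{c_1M}$ for a constant $c_1>0$.

**Step 3: the score.** Put $X=c_1M+4\log\ell'$ on central cubes and $X=-3+4\log\ell'$ on all others. Then $\kappa'\ell'^4\ge e^X$ on labelled cubes. Central cubes have total volume at least $2^{-d-1}$, so
$$\mathbb EX\ge2^{-d-1}c_1M-3-C\log M\ge2$$
for large $M$. Each point takes part in $O(\log K)$ operations, and each operation changes sizes, sides and $C^3$ bounds by a factor at most $K^C$. This gives (v) and the lower bound on $X$. ∎

## 4. Proof of Theorem 3 and of the sharpness in Theorem 2

Take $\nu=2d+6$. Start from $w=|x|^2-30$, with label $2\cdot\mathbf 1$ on a cube $Q\subset B_{1/2}$ of side $\ell_0$ with a vertex at 0. Apply cycles repeatedly to the active cubes, and leave frozen and waste cubes alone.

A *stage* consists of $J=\lfloor cK^n\rfloor$ cycles. For small $c$, Lemma 3.3(ii) shows that a point becomes frozen or waste during a stage with probability at most $\frac14$. Set its later scores equal to 2. By (iii) and Azuma's inequality, the scores of a stage sum to less than $J$ with probability at most $\exp(-cJ/\log^6K)\le\frac14$.

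So with conditional probability at least $\frac12$, a stage ends in an active cube, and multiplies both $\kappa$ and $\kappa\ell^2$ by at least $e^J$.

After $k$ stages put $u=-w$. This is a smooth positive function on $B_5$ with $u(0)=30$. By (2), it is a supersolution for $\lambda=1/(2dK)$. Using (iv), on a subset of $Q$ of measure at least $2^{-k}|Q|$ we have
$$u\ge\ell_0^2e^{kJ},\qquad\underline\Theta_u\ge\max_j(-u_{jj})\ge e^{kJ}.\tag{4}$$

There is a bounded variant. Before each cycle, subdivide the active cubes so finely that the $m$-th cycle changes $w$ by at most $2^{-m}$. Labels, scores and probabilities are unchanged. Then $|u|\le31$, and the second inequality in (4) still holds.

For Theorem 3(a), take $K=\lfloor\Lambda/(2d)\rfloor$ and let $k\to\infty$. If $\varepsilon\ge1/J$, then $2^{-k}e^{\varepsilon kJ}\to\infty$. The bounded variant gives $u_k$, and the original one, divided by 30, gives $v_k$.

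For the logarithmic statements take $k=1$ and $|Q|=K^{-p}$. Outside $Q$ the function $u$ is concave. So we may choose $\lambda\ge1/(2dK)$ continuous, equal to $1/(2dK)$ on $Q$ and to 1 outside $2Q$. Then $\int\lambda^{-p}\le C$. By (4), the $\tau$-th logarithmic moments are at least $cK^{n\tau-p}$, which tends to infinity when $\tau>q$. ∎

## 5. The lower bounds in Theorem 1

Let $d\ge3$ and $p\ge d(d-1)$. Put
$$\nu=4dp+2d+6,\qquad N=K^n,\qquad S=K^d.$$

**Proposition 5.1.** For every large $K$ there are a smooth diagonal matrix field $0<a\le I$ and a smooth $u>0$ on $B_{5N}$ with $a:D^2u=0$,
$$N^{-d}\int_{B_{5N}}\lambda_{\min}(a)^{-p}\le C(1+N^{q-d}),\qquad\sup_{B_N}u\ge e^{N/2}\inf_{B_N}u.$$

This implies the remaining parts of Theorem 1 after rescaling to $B_5$. For $q=d$ the integral stays bounded as $N\to\infty$. That proves (a) for $p=d(d-1)$, and hence for smaller $p$, since $\lambda\le1$. For $q>d$, take the largest $K$ with $C(1+N^{q-d})\le\Gamma$ to get the lower bound in (b).

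We now work with two functions $w^1,w^2$, each with its own label. The function $w^1$ will be the subsolution and $-w^2$ the supersolution. We lower both until $w^1+w^2<0$.

### 5.1 Swapping

When a cycle freezes, the next lemma lets us continue with one of the two functions.

**Lemma 5.2.** Let $h^1,h^2$ be $\Lambda$-admissible labels on the unit cube, of sizes $\kappa_1,\kappa_2$, with $1\le\Lambda\le K^2$. There are $0\le P^1,P^2\in C_c^\infty((0,1)^d)$, with $\|P^i\|_{C^3}\le K^C\kappa_i$, and a partition into cubes of side $\delta^3$ such that:

* Each $h^i-\mathbf dP^i$ is everywhere $C_1\Lambda$-admissible, with size at least $\kappa_i/2$.
* Outside waste cubes of total volume at most $C\delta$, there are new $C_1\Lambda$-admissible labels with sizes in $[\kappa_i,\Lambda\kappa_i]$. On each cube one of the two labels is 1-admissible.

*Proof.* Choose a largest entry of each label. Since $d\ge3$, some direction $j$ differs from both chosen positions. Let $\chi$ be a cutoff equal to 1 on $\{\varrho\ge\delta\}$, with $|D^r\chi|\le C\delta^{-r}$. Put
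$$P^i=2\Lambda\kappa_i\delta^4\,\chi(x)\,g(x_j/\delta^2+i/2).$$
The terms of $\mathbf dP^i$ containing derivatives of $\chi$ are at most $C\Lambda\delta\kappa_i\le\kappa_i/2$. The remaining term affects only entry $j$ and is at most $C\Lambda\kappa_i$. This proves the first assertion.

Declare the cubes in $\{\varrho\le\delta\}$ waste. On any other cube only entry $j$ changes, and $g''(x_j/\delta^2+i/2)\equiv-1$ for at least one $i$. For that $i$, replace entry $j$ by $\Lambda\kappa_i$. For the other index, replace it by $-C_1\Lambda\kappa_i$. ∎

### 5.2 One cube

**Lemma 5.3.** Fix $b_0>1$. Let $h^1$ be $\Lambda_0$-admissible of size 1, and let $h^2=e^{-8N}\mathbf 1$. For large $K$ there are $0\le P^1,P^2\in C_c^\infty((0,1)^d)$ and a partition of the unit cube into cubes, each either waste or marked by an integer $F\ge0$, with the following properties. Write $H^i=h^i-\mathbf dP^i$.

(a) All sides are at least $e^{-S/4}$, and $\|P^i\|_{C^3}\le e^{S/4}$. Each $H^i$ is everywhere $K^2$-admissible, with size at least $e^{-S/4}$.

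(b) Where $F=0$, we have $P^1\ge b_0$ and $P^2=0$.

(c) Where $F\ge1$, we have $P^1+P^2\ge b_0$, and both $H^i$ are $2C_1^FK$-admissible.

(d) $\mathbb P(F=k)\le K^{-n}C^k/(k-1)!$ for $k\ge1$, and $\mathbb P(\text{waste})\le K^{d-\nu}$.

*Proof.* On each running cube one of the two indices is *current*, and its label is $\Lambda_0$-admissible. Initially it is index 1.

A *step* applies a cycle to the current label, while the other label is inherited by the subcubes. On the resulting frozen cubes we then apply Lemma 5.2, and make the 1-admissible label current. Let $F$ count the freezes. After $F$ swaps, both vectors are $2C_1^FK$-admissible.

The score of a step is the score of its cycle, reduced by $12\log(1/\delta)$ on frozen cubes. It lies in $[-2\log^3K,C]$ and has conditional mean at least 1. Let $Y_k$ be the sum of the first $k$ scores, with scores equal to 1 after a cube has stopped. On cubes that are labelled after step $k$,
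$$(\kappa_1\ell^2)(\kappa_2\ell^2)\ge e^{Y_k-8N},\qquad\kappa_i\ell^2\le\max\{1,\min P^i\}.\tag{5}$$
Here $P^i$ is the total amount subtracted so far. The first inequality follows from Lemma 3.3(iii). The second follows from Lemma 3.3(iv), since a swap does not increase $\kappa_i\ell^2$. While $F=0$ we also have $\kappa_1\ell^2\ge e^{Y_k}$.

Besides stopping on waste cubes, we use three stopping rules.

1. If $F=0$ and $Y_k\ge\log b_0$, stop. Then (b) holds by (5).
2. At freeze number $F_0=\lceil\log K/\sqrt{\log\log K}\rceil$, declare the cube waste instead of swapping. Since $2C_1^{F_0}K\le K^2$, Lemma 5.2 is always applicable.
3. Stop after $J=20N$ steps. If $Y_J<10N$, declare the cube waste. Otherwise (5) gives $\max_iP^i\ge e^N\ge b_0$, which proves (c).

There are at most $J$ steps, so sides, sizes and $C^3$ norms are controlled by $\exp(CN\log^3K)\le e^{S/4}$. This proves (a).

For (d), let $\tau$ be the first step at which the point freezes or stops. The process $Y_k-k$ is a submartingale and $Y_\tau\le\log b_0+C$. Hence $\mathbb E\tau\le C$. By Lemma 3.3(ii), the probability of at least one freeze is at most $CK^{-n}$. Given the first freeze, the probability of $k-1$ more is at most
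$$\binom J{k-1}(CK^{-n})^{k-1}\le\frac{C^{k-1}}{(k-1)!}.$$
This proves the first bound in (d). It also shows that rule 2 creates less waste than any power of $1/K$. By Azuma's inequality, rule 3 creates waste at most $\exp(-cN/\log^6K)$. Cycles and swaps create waste at most $CJ\delta\log K$. The total is at most $K^{d-\nu}$. ∎

### 5.3 The tube

Write $x=(x_1,x')$ and put
$$w^1_0=e^{x_1}\big(e^{-|x'|^2}-e^{-d}\big),\qquad w^2_0=e^{-N}\big(|x|^2-100N^2\big),\qquad T=[-6N,6N]\times[-d,d]^n.$$
Then $w^1_0<0$ in $B_{6N}\setminus T$, and $w^2_0<0$ in $B_{10N}$.

On $T$, the vector $\mathbf dw_0^1$ is $C(d)$-admissible, with size comparable to $e^{x_1}$. Indeed, if $|x_j|\le1$ for all $j\ge2$, its first entry is at least $(e^{-n}-e^{-d})e^{x_1}$. If $|x_j|>1$ for some $j\ge2$, then entry $j$ equals $(4x_j^2-2)e^{x_1-|x'|^2}\ge ce^{x_1}$.

Divide $T$ into cubes of a small side $\ell_0(d)$, with 0 as a vertex. Choose $\Lambda_0$ and $b_0$ large in terms of $d$. Then on each cube:

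* $w^1_0$ has a $\Lambda_0$-admissible label, of size $\kappa$ comparable to $e^{x_1}$;
* $w^1_0<b_0\kappa\ell_0^2$;
* $e^{-8N}\kappa\mathbf 1$ is a label for $w^2_0$.

On each cube subtract $\kappa$ times the rescaled functions of Lemma 5.3, and call the results $w^1,w^2$. Let $G$ be the union of the waste cubes, and $G^*$ the union of their concentric triples. In $B_{6N}$ we have:

* $w^1+w^2<0$ outside $G$.
* Outside $G$ and the cubes with $F\ge1$, both $w^1<0$ and $w^2=w^2_0$.
* $\|w^i\|_{C^3}\le e^S$.
* $\mathbf dw^2$ is $K^2$-admissible with size at least $e^{-S}$. The same holds for $\mathbf dw^1$ on $T$.
* $w^1(0)=1-e^{-d}$ and $|G^*|\le CNK^{d-\nu}$.

### 5.4 Removing the waste

The set $G^*$ is so small that we can afford a much larger ellipticity ratio on it. Choose a smooth $0\le\chi\le1$, equal to 1 on $G$ and supported in $G^*$, with $\|\chi\|_{C^2}\le e^S$. Put $\epsilon=e^{-10S}$ and $L=S^2$.

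We apply the same procedure to both functions. For $w=w^1$ let $y=x/\epsilon$, and for $w=w^2$ let $y=x/\epsilon+\frac12\mathbf 1$.

Put $m=\max_jw_{jj}$. Let $c_j\ge0$ be the mollification at scale $e^{-3S}$ of the Lipschitz function $m-w_{jj}$. On $\bar B_{5N}$ it differs from $m-w_{jj}$ by at most $Ce^{-2S}$, and $\|c_j\|_{C^2}\le Ce^{4S}$. Define
$$\hat w=w-\epsilon^2\sum_jc_j\,g(y_j),\qquad V=e^{L^2(\chi-1)}\Psi_{2,L}(y),\qquad W=\hat w-V\le w.$$

We have
$$\hat w_{jj}=w_{jj}-(m-w_{jj})g''(y_j)+O(e^{-2S}).$$
Consider a point where $\mathbf dw$ is $\Lambda$-admissible and $m\ge e^{-S}$. There
$$\hat w_{jj}\ge-C\Lambda m\ \text{ for all }j,\qquad\hat w_{jj}\ge m/2\ \text{ if }w_{jj}=m\text{ or }\|y_j\|\ge\tfrac18.\tag{6}$$

The terms of $V_{jj}$ containing derivatives of $\chi$ are $o(\epsilon^{-2}V)$. So Lemma 3.1 gives
$$|\mathbf dV|\le CL^2\epsilon^{-2}V,\qquad V_{jj}\le-\tfrac14\epsilon^{-2}V\ \text{ if }\|y_j\|=\max_i\|y_i\|\ge\tfrac18.\tag{7}$$

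There are two cases.

* Suppose that $\chi=0$, or that all $\|y_j\|\le\frac18$. Then $V+|\mathbf dV|\le e^{-2S}$ by Lemma 3.1(a),(b). By (6), $\mathbf dW$ is $C\Lambda$-admissible.
* Otherwise take $j$ with $\|y_j\|$ largest. By (6) and (7), $W_{jj}\ge m/2+\epsilon^{-2}V/4$, and every entry is at least $-C\Lambda m-CL^2\epsilon^{-2}V$. So $\mathbf dW$ is $C\max(\Lambda,L^2)$-admissible.

Call the resulting functions $W^1,W^2$. We claim that
$$W^1+W^2<0\quad\text{on }\bar B_{5N}.$$
Outside $G$ this follows from $W^i\le w^i$. For each $j$, at least one of $\|x_j/\epsilon\|$ and $\|x_j/\epsilon+\frac12\|$ is at least $\frac14$. Since $d\ge3$, one of the two choices of $y$ has two such coordinates. On $G$, Lemma 3.1(b) shows that the corresponding $V$ exceeds $e^{2S}>w^1+w^2$. This proves the claim.

Put $z=-W^2$ and $x_0=Ne_2/2$. The first case above applies to $W^1$ at 0 and to $W^2$ at $x_0$. Hence
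$$W^1<z,\qquad z>0,\qquad W^1(0)\ge\tfrac12,\qquad z(x_0)\le101N^2e^{-N}.\tag{8}$$

Define $\Lambda(x)$ to be $CK^{4d}$ on $G^*$, to be $CC_1^FK$ on the cubes with $F\ge1$, and to be $C$ elsewhere. Where these closed sets overlap, take the largest value. We have shown that $\mathbf dW^2$ is $\Lambda(x)$-admissible everywhere, and that $\mathbf dW^1$ is $\Lambda(x)$-admissible on $\{W^1\ge0\}$. Since $|T|\le CN$, Lemma 5.3(d) gives
$$\int_{B_{5N}}\Lambda^p\le CN^d+CNK^{p-n}\sum_{k\ge1}\frac{C^kC_1^{pk}}{(k-1)!}+CNK^{4dp+d-\nu}\le C(N^d+N^q).\tag{9}$$

### 5.5 The solution

The strict inequality (2) persists in a neighbourhood of each point. A partition of unity therefore gives smooth diagonal fields $0<a^1,a^2\le I$ on $\bar B_{5N}$ with
$$a^1:D^2W^1>0\ \text{ on }\{W^1\ge0\},\qquad a^2:D^2z<0\ \text{ everywhere}.$$
Near points where $W^1<0$ we use the identity matrix for $a^1$.

If the partition is fine enough, all diagonal entries are at least $1/(d\Lambda_\eta)$, where $\Lambda_\eta(x)=\max_{\bar B_\eta(x)}\Lambda$ and $\eta>0$ is as small as we like. The function $\Lambda$ is bounded and upper semicontinuous, so $\Lambda_\eta\downarrow\Lambda$ as $\eta\downarrow0$. Fix $\eta$ so that $\Lambda_\eta$ satisfies (9) with a doubled constant.

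Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. Put
$$\tilde a(x,s)=a^1(x)+\vartheta\Big(\frac{s-W^1(x)}{z(x)-W^1(x)}\Big)\big(a^2(x)-a^1(x)\big).$$
For fixed $K$ this field is smooth and uniformly elliptic. The problem
$$\tilde a(x,u):D^2u=0\ \text{ in }B_{5N},\qquad u=z\ \text{ on }\partial B_{5N}$$
has a smooth solution. Indeed, map $v\in C^\alpha(\bar B_{5N})$ to the solution of the linear problem with coefficients $\tilde a(x,v)$. This map is continuous and compact by Schauder theory [GT, Theorems 6.6 and 6.14]. For small $\alpha$ its range is bounded, by the global Krylov–Safonov Hölder estimate [GT, Corollary 9.29]. Schauder's fixed point theorem gives a solution, and interior regularity makes it smooth.

By the maximum principle, $u>0$. At a positive maximum of $u-z$ we would have $\tilde a=a^2$ and $a^2:D^2(u-z)>0$, which is impossible. At a positive maximum of $W^1-u$ we would have $W^1>0$, $\tilde a=a^1$ and $a^1:D^2(W^1-u)>0$, which is also impossible. Hence $W^1\le u\le z$.

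By (8), $u(0)/u(x_0)\ge e^{N/2}$ for large $N$. The field $a(x)=\tilde a(x,u(x))$ is smooth and diagonal, and its smallest eigenvalue is at least $1/(d\Lambda_\eta)$. So (9) gives the integral bound. This proves Proposition 5.1 and completes the proof of Theorem 1. ∎

**Remark.** Section 5.4 uses a very large ellipticity ratio on a very small set. So the construction does not determine the best Harnack constant in the uniformly elliptic case $p=\infty$.
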